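# On the complexity of nonsmooth convex optimization on Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how accurately a nonsmooth geodesically convex problem can be solved when no second-order condition or error bound is available. We give a deterministic first-order method that reaches accuracy $\varepsilon$ on any $d$-dimensional manifold with bounded sectional curvature in $(d\log\frac1\varepsilon)^{O(\log\log\frac1\varepsilon)}$ operations. To our knowledge, all earlier bounds for general manifolds are polynomial in $1/\varepsilon$ or exponential in $d$. The method works with arbitrary retractions. It rests on a perturbation estimate for ball-constrained tangent-space models: minimizers over balls of radius $\rho^2$ supply valid cutting planes for the problem over a ball of radius $\rho$, although the model is nonconvex. We also prove that the quasi-polynomial bound is optimal, up to the constant in the exponent, for methods that access the objective and the metric locally. When $d$ and $\log\frac1\varepsilon$ are at most $s$, the complexity of such methods is $s^{\Theta(\log s)}$, even on flat manifolds and with randomization.

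## 1 Introduction

We are concerned with the nonsmooth problem

$$\min\ f(x)\quad \text{s.t.}\quad x\in\mathcal M, \tag{1.1}$$

where $\mathcal M$ is a complete $d$-dimensional Riemannian manifold and $f$ is Lipschitz continuous and geodesically convex on the region of interest. Composite objectives $f_0+h\circ G$ are of this kind when $f_0$ and the components of $G$ are geodesically convex and $h$ is finite, convex and nondecreasing. Examples include geometric medians, smallest enclosing balls, scaling problems [1, 13], and exact penalties of constrained convex problems.

Two kinds of convergence results are known for nonsmooth optimization on manifolds. The first is fast but needs regularity. Zhou, Ding and Zhang [23] obtain local linear and superlinear rates from second-order sufficient conditions, and weaker conditions of this type remain under study [2]. The second needs only convexity but is slow: the subgradient method takes $O(\varepsilon^{-2})$ steps [9, 22].

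In Euclidean space there is no such tradeoff, because the ellipsoid method solves every Lipschitz convex problem with $O(d^2\log\frac1\varepsilon)$ subgradients and $O(d^2)$ operations per step [10, 17]. Criscitiello, Martínez-Rubio and Boumal [7] asked whether a method polynomial in $d$ and $\log\frac1\varepsilon$ exists on manifolds, and gave one for constant curvature. Rusciano [20] showed that few subgradients suffice on Hadamard manifolds, but the argument uses centerpoints for which no efficient procedure is known. Interior-point methods [13] require a self-concordant barrier for the given problem.

A natural approach, used systematically in [23], replaces (1.1) near $x$ by the tangent-space model

$$\min\ f\circ R_x(\xi)\quad\text{s.t.}\quad \xi\in T_x\mathcal M,\ \|\xi\|\le\rho, \tag{1.2}$$

where $R$ is a retraction. It is shown in [23] that strong variational sufficiency does not depend on $R$, and the corresponding question for convexity without a modulus is left open. In that case (1.2) need not be convex on any neighborhood. Its sublevel sets can be thin and curved, so a subgradient cut may remove every good point. We show that a weaker inequality does survive every change of retraction, and we determine the complexity of minimizing functions that satisfy it.

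Our first main result is an algorithm. Put $L=\log_2(2/\varepsilon)$. We solve (1.1) with

$$(dL)^{O(\log L)}$$

subgradient evaluations and operations, times a factor linear in the size of the domain (Theorem 3 and Corollary 1). The key step is a perturbation result, Theorem 1. The direction from the center of a small ball to the minimizer over that ball satisfies a strong variational inequality at the solution of a much larger ball problem. This lets us square the radius at each level of a recursion, so about $\log_2 L$ levels suffice.

Our second main result is a matching lower bound (Theorem 4 and Corollary 2). It applies to every method that learns $f$ and the metric through local information, which includes derivatives of all orders and retractions built from them. Thus the question of [7] has a negative answer when the manifold is specified by its metric tensor. If exact geodesics of arbitrary length are available at unit cost, our upper bound still holds but our lower bound does not. We do not settle whether a polynomial method exists in that model.

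Several ingredients come from earlier work. Ball-constrained subproblems are used as oracles in [4, 11] and, on manifolds, in [7, 16]. Our outer loop is the standard one from these papers. The ellipsoid method was applied to variational inequalities in [15], and coordinates built from distance functions are classical [14]. The hard instances are related to the zero-chains of [3] and to Nesterov's Chebyshev–Rosenbrock functions [12]. To our knowledge, the estimate between the radii $\rho$ and $\rho^2$, the resulting recursion, and the lower bound are new.

The paper proceeds as follows. Section 2 collects background material. Section 3 describes the convexity that tangent-space models retain, and Section 4 proves the perturbation estimate. Section 5 develops the algorithm, Section 6 proves the lower bound, and Section 7 concludes.

## 2 Preliminaries and notations

We write $\mathbb B(x,\rho)$ for a closed Euclidean ball and $\mathbb U$ for the open Euclidean unit ball. On $\mathcal M$, the distance is $\operatorname{dist}$, open balls are $\mathcal B(x,r)$, and the exponential mapping is $\operatorname{Exp}$. A retraction is a smooth mapping $R:T\mathcal M\to\mathcal M$ with $R_x(0)=x$ and $DR_x(0)=\mathrm{id}$.

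An open set $\mathcal U\subseteq\mathcal M$ is *strongly convex* if any two of its points $p,q$ are joined by a unique minimizing geodesic and this geodesic lies in $\mathcal U$. Its initial velocity on $[0,1]$ is denoted by $\operatorname{Exp}_p^{-1}q$. A function is *geodesically convex* on $\mathcal U$ if it is convex along these geodesics.

The symbol $\partial$ denotes the Clarke subdifferential. We use the following standard facts.

- **(F1)** If $c$ is a local $C^1$ diffeomorphism, then $\partial(f\circ c)(u)=Dc(u)^*\partial f(c(u))$. If $z$ minimizes a locally Lipschitz function $\varphi$ over a closed convex set $K$, then $0\in\partial\varphi(z)+N_K(z)$. See [5, Chapter 2].
- **(F2)** If $f$ is geodesically convex on $\mathcal U$, then $v\in\partial f(p)$ if and only if $f(q)\ge f(p)+\langle v,\operatorname{Exp}_p^{-1}q\rangle$ for all $q\in\mathcal U$. See [9, 21] for this notion of subgradient.
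- **(F3)** Suppose that on $\mathcal B(x,4r)$ the sectional curvatures lie in $[-r^{-2},r^{-2}]$ and the injectivity radius is at least $4r$. Then $\mathcal B(x,a)$ is strongly convex for $a\le r$. If $\operatorname{dist}(p,x)=r$, then $\operatorname{dist}(\cdot,p)$ is smooth on $\mathcal B(x,r/2)$, with Hessian of norm at most $\coth(1/2)/r<3/r$. These follow from the convexity radius estimate and the Hessian comparison theorem [18, Chapter 6].

A *first-order oracle* for a function $\varphi$ on $\Omega\subseteq\mathbb R^n$ receives a point $u$ and a tolerance $\theta>0$. It returns a point $\tilde u\in\Omega$ with $\|\tilde u-u\|\le\theta$, the value $\varphi(\tilde u)$, and some $g\in\partial\varphi(\tilde u)$. The usual oracle has $\tilde u=u$. The tolerance will allow us to invert charts approximately. We count real arithmetic operations, including square roots, and $C$ denotes an absolute constant that may change from line to line.

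The *ellipsoid method* on $K=\mathbb B(x,R)\subset\mathbb R^n$, $n\ge2$, starts from the ellipsoid $K$. At each step it takes the current center $u$ and a vector $v\neq0$. It then passes to the smallest ellipsoid containing the part of the current one on which $\langle v,\cdot-u\rangle\ge0$. If $u\notin K$, we always take $v=x-u$. If $u\in K$, we call $u$ a *feasible center*, and $v$ must be supplied. A step costs $O(n^2)$ operations and multiplies the volume by at most $e^{-1/(2n+2)}$ [10, Chapter 3].

**Lemma 1.** *Let $R\le\frac12$, $w\in K$ and $\theta\in(0,1)$. If $\langle v,w-u\rangle\ge\theta\|v\|$ at every feasible center of the first $T$ steps, then $T\le2n(n+1)\ln(1/\theta)$.*

*Proof.* The set $w+\theta(K-w)$ lies in $K\cap\mathbb B(w,\theta)$, so no cut removes any of its points. Comparing volumes gives $\theta^n\le e^{-T/(2n+2)}$. ∎

## 3 Convexity of tangent-space models

In this section we introduce a class of functions that is closed under changes of coordinates, and show that it contains the local models of geodesically convex functions.

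### 3.1 An invariant form of convexity

**Definition 1.** Let $\Omega\subseteq\mathbb R^n$ be open and convex, and let $\kappa\ge0$. A locally Lipschitz function $\varphi:\Omega\to\mathbb R$ is *$\kappa$-convex* if

$$\varphi(w)\ge\varphi(u)+\langle g,w-u\rangle-\kappa\|g\|\,\|w-u\|^2\qquad\forall\,u,w\in\Omega,\ g\in\partial\varphi(u). \tag{3.1}$$

This is a special case of the inequalities studied in [19]. The error term vanishes with $g$, so every stationary point is a global minimizer.

**Proposition 1.** *Let $\varphi$ be $\kappa$-convex on $\Omega$, let $\Omega'\subseteq\mathbb R^n$ be open and convex, and let $c:\Omega'\to\Omega$ be a $C^2$ mapping with $\|Dc\|\le\alpha$, $\|(Dc)^{-1}\|\le\beta$ and $\|D^2c\|\le\gamma$. Then $\varphi\circ c$ is $\beta(\kappa\alpha^2+\gamma/2)$-convex.*

*Proof.* By (F1), each $g\in\partial(\varphi\circ c)(u)$ equals $Dc(u)^*v$ for some $v\in\partial\varphi(c(u))$, and $\|v\|\le\beta\|g\|$. Apply (3.1) to $c(u)$, $c(w)$ and $v$. Then use $\|c(w)-c(u)\|\le\alpha\|w-u\|$ and $\|c(w)-c(u)-Dc(u)(w-u)\|\le\frac\gamma2\|w-u\|^2$. ∎

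**Remark 1.** Convexity itself is not invariant. On $\mathcal M=\mathbb R^2$ take $f(x)=|x_2|$ and the retractions $x+\xi$ and $x+(\xi_1,\xi_2-\xi_1^2)$. The models at the origin are $|\xi_2|$ and $|\xi_2-\xi_1^2|$, and the minimizers of the second form a parabola. So the invariance discussed in [23, Section 4.2] fails without strong convexity. By Proposition 1, being locally $\kappa$-convex for some $\kappa$ is independent of the retraction. The class also contains the hidden convex functions of [8] whose hidden change of variables has bounded second derivatives.

### 3.2 Local models of geodesically convex functions

From now on, $f$ is geodesically convex and $M$-Lipschitz on a strongly convex open set $\mathcal U$.

**Definition 2.** Let $H>0$ and $a=1/(8H)$. An *$H$-chart* at $x$ is a $C^2$ mapping $\phi:\mathcal B(x,a)\to\mathbb R^d$ such that $\mathcal B(x,a)$ is a strongly convex subset of $\mathcal U$, $\phi(x)=0$, $D\phi(x)$ is an isometry, and the covariant Hessian satisfies $\|\nabla^2\phi(\xi,\zeta)\|\le H\|\xi\|\|\zeta\|$.

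**Proposition 2.** *Let $\phi$ be an $H$-chart at $x$ and put $\ell=1/(256H)$. Then $\psi(u)=\phi^{-1}(\ell u)$ is well defined on $\mathbb U$, and the following statements hold.*

1. *The function $\varphi=(f\circ\psi)/(2M\ell)$ is $1$-Lipschitz and $2^{-8}$-convex on $\mathbb U$.*
2. *The set $\psi(\mathbb B(0,\frac12))$ contains every point within distance $\ell/4$ of $x$.*
3. *At points of $\mathbb B(0,\frac12)$, a first-order oracle for $\varphi$ with tolerance $\theta\le\frac14$ needs one value and one subgradient of $f$, and $O(\log\frac1\theta)$ evaluations of $\operatorname{Exp}$, $\phi$ and $(D\phi)^{-1}$.*

*Proof.* Integrating the Hessian along geodesics from $x$ shows that the singular values of $D\phi$ lie in $[\frac78,\frac98]$. For $p,q\in\mathcal B(x,a)$ and $\xi=\operatorname{Exp}_p^{-1}q$, Taylor's formula along the geodesic gives

$$\|\phi(q)-\phi(p)-D\phi(p)\xi\|\le\tfrac H2\|\xi\|^2\le\tfrac18\|\xi\|. \tag{3.2}$$

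Consequently,

$$\tfrac34\operatorname{dist}(p,q)\le\|\phi(p)-\phi(q)\|\le\tfrac54\operatorname{dist}(p,q), \tag{3.3}$$

so $\phi$ is a diffeomorphism onto its image.

For $u\in\mathbb U$, consider Newton's iteration

$$y_0=x,\qquad y_{i+1}=\operatorname{Exp}_{y_i}\big(D\phi(y_i)^{-1}(\ell u-\phi(y_i))\big),$$

and put $b_i=\|\ell u-\phi(y_i)\|$. We have $b_0<\ell$. By induction, step $i$ has length at most $\frac87b_i$, the steps have total length less than $3\ell<a$, and $b_{i+1}\le\frac H2(\frac87b_i)^2\le b_i/2$. Hence the iterates converge to a preimage of $\ell u$, and $\psi$ is well defined.

The point $\tilde u=\phi(y_i)/\ell$ lies within $2^{-i}$ of $u$. Together with (F1), this proves statement 3. Statement 2 and the Lipschitz bound follow from (3.3).

Finally, let $p=\psi(u)$, $q=\psi(w)$ and $g\in\partial\varphi(u)$. By (F1), (F2) and (3.2),

$$\varphi(w)-\varphi(u)\ge\langle g,\ell^{-1}D\phi(p)\xi\rangle\ge\langle g,w-u\rangle-\frac H{2\ell}\|g\|\|\xi\|^2 .$$

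Since $\|\xi\|\le\frac43\ell\|w-u\|$, inequality (3.1) holds with $\kappa=\frac89H\ell\le2^{-8}$. ∎

The next proposition gives two sources of charts. The second needs no bound on derivatives of the curvature.

**Proposition 3.**

1. *Let $R$ be a retraction and let $S\subset\mathcal U$ be compact. For all sufficiently large $H$, the local inverse $R_x^{-1}$, written in an orthonormal basis of $T_x\mathcal M$, is an $H$-chart at every $x\in S$.*
2. *Let $\mathcal B(x,4r)\subseteq\mathcal U$ satisfy the hypotheses of (F3). Take an orthonormal basis $e_1,\dots,e_d$ of $T_x\mathcal M$ and put $p_i=\operatorname{Exp}_x(-re_i)$. Then $\phi=(\operatorname{dist}(\cdot,p_i)-r)_{i=1}^d$ is an $H$-chart at $x$ with $H=3\sqrt d/r$.*

*Proof.* Statement 1 follows from the inverse function theorem and compactness. In statement 2, the gradient of $\phi_i$ at $y$ is $-\operatorname{Exp}_y^{-1}p_i/\operatorname{dist}(y,p_i)$, which equals $e_i$ at $y=x$. The remaining requirements follow from (F3). ∎

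In the first case $\psi(u)=R_x(\ell u)$. Thus $\varphi$ is a rescaled version of the model (1.2), and its oracle uses only $R_x$ and its differential.

## 4 Perturbation properties of the ball-constrained problem

We now study how the minimizer over a ball depends on the center and the radius. Throughout this section, $\varphi$ is $\kappa$-convex on $\Omega\subseteq\mathbb R^n$ and

$$\kappa\le2^{-8},\qquad 0<\sigma\le\|g\|\le1\quad\text{for all }u\in\Omega,\ g\in\partial\varphi(u). \tag{4.1}$$

The lower bound on subgradients will be arranged in Section 5 by adding one variable. We use the elementary inequality

$$\langle e,z-u\rangle\ge\frac{\|z-u\|^2}{2\rho}\qquad\text{if }\|e\|=1,\ z=x+\rho e,\ u\in\mathbb B(x,\rho). \tag{4.2}$$

**Lemma 2.** *Let $\mathbb B(x,\rho)\subset\Omega$ with $0<\rho\le\frac12$. Then $\varphi$ has a unique minimizer $z$ on this ball, and $z=x+\rho e$ for a unit vector $e$. Moreover,*

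$$\varphi(u)\ge\varphi(z)+\frac\sigma{4\rho}\|u-z\|^2\qquad\forall\,u\in\mathbb B(x,\rho), \tag{4.3}$$

$$\langle e,y-z\rangle\ge-\kappa\|y-z\|^2\qquad\forall\,y\in\Omega\text{ with }\varphi(y)\le\varphi(z). \tag{4.4}$$

*Proof.* Let $z$ be any minimizer. By (F1) and (4.1), it lies on the boundary, so $z=x+\rho e$, and $-\lambda e\in\partial\varphi(z)$ for some $\lambda\ge\sigma$. Then (3.1) reads

$$\varphi(y)\ge\varphi(z)+\lambda\big(\langle e,z-y\rangle-\kappa\|y-z\|^2\big)\qquad\forall\,y\in\Omega .$$

This gives (4.4). Combined with (4.2), it gives (4.3), which implies uniqueness. ∎

We denote the vector $e$ of Lemma 2 by $e_\rho(x)$. Fix $x$ and $\rho$, and put

$$R=\rho-\rho^2,\qquad K=\mathbb B(x,R),\qquad w=x+R\,e_\rho(x). \tag{4.5}$$

The set $K$ consists of the centers of all balls of radius $\rho^2$ inside $\mathbb B(x,\rho)$. The ball centered at $w$ contains the minimizer. Define the gap function

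$$\operatorname{gap}(u,v)=\max_{y\in K}\langle v,y-u\rangle=R\|v\|+\langle v,x-u\rangle .$$

For $u\in K$ it is $2R$-Lipschitz in $v$.

**Theorem 1.** *Assume (4.1), and let $\mathbb B(x,\rho)\subset\Omega$ with $0<\rho\le\frac12$. With the notation (4.5), every $u\in K$ satisfies*

$$\frac{\|w-u\|^2}{128}\le\big\langle e_{\rho^2}(u),\,w-u\big\rangle\le\operatorname{gap}\big(u,e_{\rho^2}(u)\big)\le7\,\|w-u\|^{1/2}. \tag{4.6}$$

*Proof.* Write $e=e_\rho(x)$, $e'=e_{\rho^2}(u)$, $a=\|e-e'\|$ and $t=\|w-u\|\le1$. The minimizers over $\mathbb B(x,\rho)$ and $\mathbb B(u,\rho^2)$ are $z=w+\rho^2e$ and $z'=u+\rho^2e'$.

The second ball lies in the first, so $\varphi(z)\le\varphi(z')$. Hence (4.4), applied to the second ball, gives $\langle e',z-z'\rangle\ge-\kappa\|z-z'\|^2$. Substituting $z-z'=(w-u)+\rho^2(e-e')$ and $\langle e',e-e'\rangle=-a^2/2$, we obtain

$$\langle e',w-u\rangle\ge\frac{\rho^2a^2}2-2\kappa t^2-2\kappa\rho^4a^2\ge\frac{\rho^2a^2}4-\frac{t^2}{128}. \tag{4.7}$$

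On the other hand, (4.2) applied to $K$ gives

$$\langle e',w-u\rangle\ge\langle e,w-u\rangle-at\ge\frac{t^2}{2\rho}-at. \tag{4.8}$$

If $a\le t/(4\rho)$, the right side of (4.8) is at least $t^2/(4\rho)$. Otherwise, the right side of (4.7) is at least $t^2/64-t^2/128$. This proves the first inequality in (4.6). The second holds because $w\in K$.

For the third, (4.7) yields $\rho^2a^2/4\le t+t^2/128\le2t$, so $\rho a\le\sqrt{8t}$. Since $\operatorname{gap}(u,e)=\langle e,w-u\rangle\le t$, it follows that

$$\operatorname{gap}(u,e')\le t+2\rho a\le t+2\sqrt{8t}\le7\sqrt t .\qquad∎$$

**Remark 2.** The constants in (4.6) do not involve $\sigma$. In contrast, (3.1) and (4.3) guarantee that a subgradient cut retains the minimizer only when $\kappa\rho$ is at most of order $\sigma$. Theorem 1 carries valid cuts from this tiny radius up to a constant radius.

## 5 Application I: a nested cutting-plane method

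By Theorem 1, the directions $e_{\rho^2}(u)$ provide both cuts and a stopping test for computing $e_\rho(x)$. We first apply this recursively to one local model, and then return to the manifold.

### 5.1 Solving the tangent-space model

Let $n\ge2$ and assume (4.1).

> **Algorithm 1.** $\operatorname{Direction}(x,\rho,\eta)$
>
> **Input:** a ball $\mathbb B(x,\rho)\subset\Omega$ with $\rho\le\frac12$, and $0<\eta\le2^{-8}\rho$.
>
> 1. If $\rho\le\sigma$, put $\theta=\eta^5$ and run $\lfloor2n(n+1)\ln(1/\theta)\rfloor+1$ steps of the ellipsoid method on $\mathbb B(x,\rho)$. At each feasible center, call the oracle with tolerance $\theta$ and cut with $v=-g$. Return $(u-x)/\rho$, where $u$ is the feasible center with the smallest reported value.
> 2. If $\rho>\sigma$, put $R=\rho-\rho^2$ and run the ellipsoid method on $\mathbb B(x,R)$. At each feasible center $u$, compute $v=\operatorname{Direction}(u,\rho^2,\eta^{12})$. If $\operatorname{gap}(u,v)\le\eta^5$, return $(u-x)/R$. Otherwise, cut with $v$ and continue.

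**Proposition 4.** *Algorithm 1 returns a vector of norm at most $1$ within distance $\eta$ of $e_\rho(x)$. Apart from the work inside its recursive calls, it performs at most $Cn^2\ln(1/\eta)$ ellipsoid steps.*

*Proof.* The norm bound holds because the returned center is feasible. We prove the rest by induction on the number of squarings needed to bring $\rho$ to at most $\sigma$.

Suppose first that $\rho\le\sigma$, and let $z=x+\rho e_\rho(x)$. For a feasible center $u$, put $\Delta=\varphi(u)-\varphi(z)$. By (4.3), $\|u-z\|^2\le4\Delta$. Applying (3.1) at the point $\tilde u$ returned by the oracle gives

$$\langle-g,z-u\rangle\ge\varphi(\tilde u)-\varphi(z)-\kappa\|z-\tilde u\|^2-\theta\ge\Delta-2\theta-8\kappa\Delta-2\kappa\theta^2\ge\frac\Delta2-3\theta .$$

If $\Delta\ge8\theta$, this is at least $\theta\ge\theta\|g\|$. By Lemma 1, some feasible center therefore has $\Delta<8\theta$. Reported values differ from the values at the centers by at most $\theta$, so the selected center has $\Delta\le10\theta$. Hence $\|u-z\|^2\le40\eta^5\le\eta^4$, and the output has error at most $\eta^2/\rho\le\eta$.

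Now let $\rho>\sigma$. The recursive calls have admissible inputs, so $\|v\|\le1$ and $\|v-e_{\rho^2}(u)\|\le\eta^{12}$ by induction. Replacing $e_{\rho^2}(u)$ by $v$ thus changes the gap by at most $\eta^{12}$. Let $w$ be as in (4.5) and put $t=\|w-u\|$.

If the stopping test succeeds, (4.6) gives $t^2\le128(\eta^5+\eta^{12})\le\eta^4$. The output then has error $t/R\le2\eta^2/\rho\le\eta$.

If the test fails, (4.6) gives $7\sqrt t\ge\eta^5/2$, so $t\ge\eta^{11}$ and $\eta^{12}\le t/256$. Using (4.6) again,

$$\langle v,w-u\rangle\ge\frac{t^2}{128}-\eta^{12}t\ge\frac{t^2}{256}\ge\eta^{23}\|v\| .$$

By Lemma 1, the test must succeed within $46n(n+1)\ln(1/\eta)+1$ steps. ∎

For $\varepsilon\in(0,\frac12]$, we write

$$L=\log_2(2/\varepsilon),\qquad Q(d,\varepsilon)=(Cd^2L^3)^{\lceil\log_2L\rceil+1},$$

where $C$ is a sufficiently large absolute constant.

**Theorem 2 (Complexity of the local model).** *Let $\varphi$ be $1$-Lipschitz and $2^{-8}$-convex on $\mathbb U\subset\mathbb R^d$. A deterministic algorithm finds $\tilde u\in\mathbb U$ with*

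$$\varphi(\tilde u)\le\min_{\mathbb B(0,1/2)}\varphi+\varepsilon \tag{5.1}$$

*using at most $Q(d,\varepsilon)$ oracle calls and $O(d^2Q(d,\varepsilon))$ arithmetic operations. All calls are made at points of $\mathbb B(0,\frac12)$, with tolerances satisfying $\log(1/\theta)\le CL^5$.*

*Proof.* Define $\Phi(u,t)=\frac12(\varphi(u)+\varepsilon t)$ on $\mathbb U\times\mathbb R$. Its subgradients are $\frac12(g,\varepsilon)$ with $g\in\partial\varphi(u)$. Hence $\Phi$ is $2^{-8}$-convex and satisfies (4.1) with $n=d+1$ and $\sigma=\varepsilon/2$.

Let $(z,t)$ minimize $\Phi$ over the ball of radius $\frac12$ about the origin. Comparison with the points $(u,0)$ of that ball gives

$$\varphi(z)\le\min_{\mathbb B(0,1/2)}\varphi+\varepsilon/2.$$

Apply Algorithm 1 to $\Phi$ with $x=0$, $\rho=\frac12$ and $\eta=2^{-9}\varepsilon$. Let $\hat u$ consist of the first $d$ entries of half the output. Call the oracle at $\hat u$ with tolerance $\eta$, and return its point $\tilde u$. By Proposition 4, $\|\tilde u-z\|\le\frac32\eta$, which proves (5.1).

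At depth $j$ of the recursion, the radius is $2^{-2^j}$ and the accuracy parameter is $\eta^{12^j}$. The recursion therefore ends at depth $k=\lceil\log_2L\rceil$, and a call at depth $j$ performs at most $Cd^212^jL$ steps. The total number of steps is at most

$$2\prod_{j=0}^kCd^212^jL=2\big(Cd^2L\,12^{k/2}\big)^{k+1}.$$

Since $12^{k/2}\le4^k\le4L^2$, all the stated bounds follow. The balls in the recursion are nested, which proves the claim about the query points. ∎

### 5.2 Global complexity on the manifold

Let $x^*$ minimize $f$ over $\mathcal U$, let $x^0\in\mathcal U$, and put $S=\{x\in\mathcal U\mid f(x)\le f(x^0)\}$. Suppose that $\operatorname{dist}(x,x^*)\le D$ on $S$ and that an $H$-chart is available at each point of $S$. By increasing $H$, we may assume that $HD\ge1$.

> **Algorithm 2.** Riemannian nested cutting-plane method
>
> **Input:** $x^0$ and $\varepsilon\in(0,\frac12]$. Set $T=\lceil1024\,HD\ln(2/\varepsilon)\rceil$.
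>
> For $i=0,\dots,T-1$:
>
> 1. Form the mapping $\psi$ and the model $\varphi$ of Proposition 2 at $x^i$.
> 2. Compute $\tilde u$ by Theorem 2 with accuracy $\varepsilon/16$.
> 3. Let $x^{i+1}$ be whichever of $x^i$ and $\psi(\tilde u)$ has the smaller value of $f$.

The point $\psi(\tilde u)$ is known exactly, because it is the point at which the last oracle call evaluated $f$.

**Theorem 3 (Global complexity).** *Algorithm 2 satisfies $f(x^T)-f(x^*)\le\varepsilon MD$. It uses at most*

$$CHDL\cdot Q(d,\varepsilon/16)=HD\,(dL)^{O(\log L)}$$

*values and subgradients of $f$. The number of arithmetic operations and of evaluations of $\operatorname{Exp}$, the charts and their differentials exceeds this bound by at most a factor polynomial in $d$ and $L$.*

*Proof.* All iterates lie in $S$. Put $\Delta_i=f(x^i)-f(x^*)$ and $\alpha=\ell/(4D)=1/(1024HD)$.

Consider the point at fraction $\alpha$ of the geodesic from $x^i$ to $x^*$. It lies within $\ell/4$ of $x^i$, so it belongs to $\psi(\mathbb B(0,\frac12))$ by Proposition 2. By convexity, its value is at most $f(x^i)-\alpha\Delta_i$. Thus (5.1) gives

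$$\Delta_{i+1}\le(1-\alpha)\Delta_i+\frac{M\ell\varepsilon}8 .$$

Since $\Delta_0\le MD$, we obtain $\Delta_T\le e^{-\alpha T}MD+\varepsilon MD/2\le\varepsilon MD$. The operation counts follow from Theorem 2 and Proposition 2. ∎

By Proposition 3, the theorem applies to every retraction when $S$ is compact. With distance charts, the constants depend only on the curvature and the injectivity radius.

**Corollary 1.** *Let $\mathcal M$ have sectional curvatures in $[-\mathsf K,\mathsf K]$ and injectivity radius at least $\iota\in(0,\infty]$. Suppose that $\mathcal B(x^0,3r)$ is strongly convex and that $\operatorname{dist}(\cdot,x^0)$ is geodesically convex on it; both conditions are automatic on Hadamard manifolds. Let $f$ be geodesically convex and $M$-Lipschitz on this ball.*

*Then a deterministic algorithm minimizes $f$ over the closed ball of radius $r$ about $x^0$, with error at most $\varepsilon Mr$, using*

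$$\big(1+r\sqrt{\mathsf K}+r/\iota\big)\,(dL)^{O(\log L)}$$

*first-order queries, arithmetic operations, and evaluations of $\operatorname{Exp}$, $\operatorname{Exp}^{-1}$ and the metric.*

*Proof.* The function

$$F=f+2M\max\{\operatorname{dist}(\cdot,x^0)-r,\,0\}$$

is geodesically convex and $3M$-Lipschitz on $\mathcal U=\mathcal B(x^0,3r)$. Radial projection onto the closed ball of radius $r$ does not increase $F$. Hence a minimizer of $f$ on that ball minimizes $F$ on $\mathcal U$.

Moreover, $F(x)\le F(x^0)$ implies $\operatorname{dist}(x,x^0)\le2r$, so we may take $D=3r$. Proposition 3 applies at all such points with radius $\min\{r/4,\iota/4,\mathsf K^{-1/2}\}$. Run Algorithm 2 on $F$ with accuracy $\varepsilon/9$ and project the result. ∎

## 6 Application II: the complexity of retraction-based methods

We now show that Theorem 2 identifies the correct order of complexity when the geometry is accessed locally. Earlier lower bounds, such as those of [6], treat the manifold as known and count only subgradient queries.

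Consider a smooth Riemannian metric on $\mathbb R^d$ and a geodesically convex function $f$. A *local query* at $x\in[-1,1]^d$ returns the germs at $x$ of $f$ and of the metric tensor. It therefore determines the whole subdifferential, the Christoffel symbols, the curvature, and the Taylor expansion of $\operatorname{Exp}_x$ to every order. Computation between queries is unrestricted.

**Theorem 4 (Lower bound).** *For every integer $p\ge2$ there is a constant $B$ with the following property. Let $m\ge2$ and $k\ge1$ be integers, let $d=mk$, and suppose that*

$$\log_2(1/\varepsilon)\ge Bd^2(p+4)^k .$$

*For every randomized algorithm that makes at most $m^k-2$ local queries, there are a norm $h$ and a smooth diffeomorphism $c$ of $\mathbb R^d$ such that:*

1. *the mapping $c-\mathrm{id}$ and its derivatives up to order $p$ have norm at most $2^{-d-10}$;*
2. *the function $f=h\circ c$ is $1$-Lipschitz and $2^{-8}$-convex, and attains its minimum value $0$ in $\mathbb B(0,\frac12)$;*
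3. *$f$ is geodesically convex for the complete flat metric $\langle Dc\,\cdot,Dc\,\cdot\rangle$;*
4. *on this instance, the output $x$ satisfies $f(x)>\varepsilon$ with probability at least $\frac12$.*

The construction splits the variables into $k$ blocks of size $m$. The correct value of a variable can be observed only when all later variables are nearly correct. Correcting it changes the correct values in all later blocks.

*Proof.* Put $N=m^k\le2^d$. We treat the output as one more query, so that there are fewer than $N$ queries. An output outside the cube will fail automatically. Throughout, $B$ is taken sufficiently large in terms of $p$.

*Step 1: the random instance.* Let $I_j=\{(j-1)m+1,\dots,jm\}$, and let $x_{<j}$ denote the first $(j-1)m$ entries of $x$. Define

$$\delta_1=2^{-Bd},\qquad\tau_j=\delta_j^{\,p+3},\qquad\delta_{j+1}=\delta_j\tau_j,\qquad\tau=\tau_k/2 .$$

Fix a smooth function $\chi\ge0$ with compact support in $(-1,1)$ and $\sum_{\nu\in\mathbb Z}\chi(t-\nu)=1$. Let

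$$\Lambda_j=\{\nu\in\mathbb Z^{(j-1)m}\mid\|\nu\|_\infty\le\delta_j^{-1}+1\},$$

which is a single point when $j=1$. Take independent standard Gaussian variables $Z^a_\nu$ for $a\in I_j$ and $\nu\in\Lambda_j$. For $a\in I_j$, set

$$c_a(x)=x_a-\delta_j^{\,p+2}\sum_{\nu\in\Lambda_j}Z^a_\nu\prod_{i\le(j-1)m}\chi\Big(\frac{x_i}{\delta_j}-\nu_i\Big),\qquad h(y)=\frac12\max_{1\le a\le d}\tau^{\,d-a}|y_a| . \tag{6.1}$$

The mapping $c$ is triangular with unit diagonal, hence a smooth diffeomorphism.

Call $Z$ *regular* if $|Z^a_\nu|\le1/\delta_j$ for all $j$, $a\in I_j$ and $\nu\in\Lambda_j$. The probability that this fails is at most

$$\sum_j2m(5/\delta_j)^de^{-1/(2\delta_j^2)}\le\frac1{10}.$$

For regular $Z$, each partial derivative of $c_a-x_a$ of order at most $p$ is bounded by $C_p\delta_j$, where $C_p$ depends only on $p$ and $\chi$. Indeed, the undifferentiated factors in (6.1) sum to at most one, and there are at most $p$ differentiated factors.

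This gives statement 1. It also shows that $c_a$ is $2$-Lipschitz in $x_{<j+1}$ for the maximum norm. Statement 2 follows from statement 1 and Proposition 1. Statement 3 holds because $c$ is an isometry onto Euclidean space.

Say that $a\in I_j$ is *solved* at $x$ if $|c_a(x)|\le\tau_j$. The hypothesis on $\varepsilon$ gives $\varepsilon\le\tau^d/2$. Hence $f(x)\le\varepsilon$ implies that every index is solved at $x$.

*Step 2: a stronger oracle.* For a query $x$, let

$$\mathcal N_j(x)=\{\nu\in\Lambda_j\mid\|x_{<j}/\delta_j-\nu\|_\infty<1\}.$$

This set has at most $2^d$ elements. Near $x$, only these nodes contribute to (6.1), and their weights sum to one. We answer the query in two stages.

- For all $j$ and $a\in I_j$, reveal the differences $Z^a_\nu-Z^a_{\nu'}$ with $\nu,\nu'\in\mathcal N_j(x)$.
- Reveal $c_d(x),c_{d-1}(x),\dots$ in this order, stopping after the first unsolved index. We say that these indices are *read* at $x$.

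The differences determine the germ of $Dc$, and hence that of the metric. Together with the values, they determine the germ of $c_a$ for each index that is read.

Suppose that $Z$ is regular and that the reading stops at an unsolved index $a$. For $b<a$ we have

$$\tau^{d-b}|c_b(x)|\le2\tau^{d-a+1}=\tau^{d-a}\tau_k<\tau^{d-a}|c_a(x)| .$$

Unread indices therefore do not affect the germ of $f$. So for regular $Z$, these answers determine those of the local oracle. We run the algorithm with the answers simulated in this way for every $Z$, after fixing its internal randomness.

*Step 3: a first reading is rarely close to zero.* Call two queries *$j$-adjacent* if $\|x_{<j}-y_{<j}\|_\infty<2\delta_j$. All queries are $1$-adjacent. A reading of $a\in I_j$ at $x$ is *fresh* if no chain of $j$-adjacent queries made so far connects $x$ to an earlier query at which $a$ was read.

Consider a fresh reading. Let $\mathcal C$ be the union of the sets $\mathcal N_j(y)$ over all queries $y$ connected to $x$ in this way, including $x$. Then $|\mathcal C|\le N2^d\le4^d$. The node set of any other query made so far is disjoint from $\mathcal C$, since two queries that share a node are $j$-adjacent.

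Add a common constant to the variables $Z^a_\nu$, $\nu\in\mathcal C$. This changes none of the data revealed so far, but it changes the sum in (6.1) by that constant. The revealed data are adaptively chosen linear measurements of $Z$. Conditionally on them, $Z$ is therefore a standard Gaussian on the affine subspace they define.

It follows that $c_a(x)$ is conditionally Gaussian with standard deviation at least $\delta_j^{\,p+2}|\mathcal C|^{-1/2}\ge\delta_j^{\,p+2}2^{-d}$. The conditional probability that $|c_a(x)|\le3\tau_j$ is thus at most $3\cdot2^d\delta_j$. There are at most $dN$ readings. With probability at least $1-3d\,4^d\delta_1\ge\frac9{10}$, we conclude that

$$|c_a(x)|>3\tau_j\quad\text{at every fresh reading of an index }a\in I_j,\ 1\le j\le k. \tag{6.2}$$

*Step 4: counting queries.* Assume that $Z$ is regular and that (6.2) holds. We prove the following claim by downward induction on $j=k+1,\dots,1$.

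> If all indices in $I_j\cup\dots\cup I_k$ are solved at a query $x$, then at least $m^{k+1-j}$ queries $y$ satisfy $\|y_{<j}-x_{<j}\|_\infty\le3N\delta_j$.

For $j=k+1$, take $y=x$. Now let $j\le k$. Every $a\in I_j$ is read at $x$. Among the queries made up to $x$ and connected to it by $j$-adjacency, let $x^{(a)}$ be the earliest at which $a$ was read. This reading is fresh, and

$$\|x^{(a)}_{<j}-x_{<j}\|_\infty\le2N\delta_j .$$

All indices greater than $a$ are solved at $x^{(a)}$. By induction, there is a family $\mathcal Y_a$ of at least $m^{k-j}$ queries $y$ with $\|y_{<j+1}-x^{(a)}_{<j+1}\|_\infty\le3N\delta_{j+1}$.

For $a<b$ in $I_j$, we have $|c_b(x^{(a)})|\le\tau_j$, whereas $|c_b(x^{(b)})|>3\tau_j$ by (6.2). The Lipschitz bound of Step 1 gives

$$\|x^{(a)}_{<j+1}-x^{(b)}_{<j+1}\|_\infty>\tau_j\ge6N\delta_{j+1}.$$

Hence the $m$ families $\mathcal Y_a$ are pairwise disjoint. Each of their members satisfies $\|y_{<j}-x_{<j}\|_\infty\le2N\delta_j+3N\delta_{j+1}\le3N\delta_j$. This proves the claim.

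For $j=1$, the claim shows that solving every index requires at least $N$ queries, which is more than the algorithm makes. Its success probability, conditional on $Z$ being regular, is therefore at most $\frac19$. Averaging over the internal randomness, we find a regular $Z$ for which statement 4 holds. ∎

**Corollary 2.** *Let $\mathcal Q(s)$ be the least number of local queries sufficient to achieve (5.1) for all $d\le s$, all $\varepsilon\in[2^{-s},\frac12]$, and all geodesically convex functions that are $1$-Lipschitz and $2^{-8}$-convex in the given coordinates. Then*

$$\mathcal Q(s)=s^{\Theta(\log s)}.$$

*This holds both for deterministic algorithms and for randomized algorithms with success probability $\frac23$.*

*Proof.* The upper bound is Theorem 2. For the lower bound, apply Theorem 4 with $p=2$, $m=\lfloor s^{1/8}\rfloor$, $k=\lfloor\frac12\log_6s\rfloor$ and $\varepsilon=2^{-s}$. For large $s$ we have $mk\le s$ and $B(mk)^26^k\le s$, while $m^k=s^{\Omega(\log s)}$. ∎

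**Remark 3.** On the instances of Theorem 4,

$$\operatorname{Exp}_x(\xi)=c^{-1}\big(c(x)+Dc(x)\xi\big),$$

so $f\circ\operatorname{Exp}_x$ is convex. Given this mapping and its differential, the ordinary ellipsoid method solves the problem with $O(d^2L)$ queries. The retraction $x+\xi$ differs from $\operatorname{Exp}_x(\xi)$ by at most $2^{-d}\|\xi\|^2$. Yet with this retraction, or with a Taylor approximation of $\operatorname{Exp}_x$ of any order, a superpolynomial number of queries is necessary. Under strong variational sufficiency the choice of retraction is immaterial [23]. Under convexity alone it can decide whether a polynomial method exists.

## 7 Conclusion

We have shown that nonsmooth geodesically convex problems on manifolds of bounded curvature can be solved in time quasi-polynomial in the dimension and the number of accurate digits. No growth condition, error bound or symmetry of the manifold is needed. The proof combines a retraction-invariant convexity inequality with a perturbation estimate between balls of radii $\rho$ and $\rho^2$. For methods with local access to the objective and the metric, the resulting complexity $s^{\Theta(\log s)}$ cannot be improved.

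It remains open whether exact exponential and logarithmic mappings allow a polynomial method on general manifolds, or on the cone of positive definite matrices. Theorem 4 shows that a polynomial method for general manifolds must use nonlocal information about their geodesics.
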